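\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathbb K}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\sR}{\mathsf R}
\newcommand{\sE}{\mathsf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Convergence of dissipative finite volume schemes]{Convergence of dissipative finite volume schemes\\ for systems of non linear conservation laws:\\ colocated and staggered schemes in one space dimension}
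\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Theorems of Lax-Wendroff type assume that the numerical solutions are bounded and converge.
We remove both assumptions for one-dimensional strictly hyperbolic systems with non-zero characteristic speeds and data of small total variation.
Every conservative and consistent semi-discrete scheme with an analytic flux, whose linearisation at one constant state is dissipative of order two, satisfies uniform BV and $L^1$-stability estimates and converges to the vanishing viscosity solution.
The BV bound and the convergence extend to explicit schemes with a time step of order $h/|\ln h|$.
No monotonicity, entropy or genuine nonlinearity is required.
We then apply this result to prove the convergence, in the presence of shocks, of an explicit staggered scheme for the full Euler equations.
\end{abstract}
\maketitle

\section{Introduction}

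According to the Lax-Wendroff theorem \cite{LW}, if the solutions of a conservative and consistent scheme are bounded and converge almost everywhere, then their limit is a weak solution.
Gallou\"et, Herbin and Latch\'e \cite{GHL} extended this statement to staggered discretisations on general meshes, with a view to the schemes for the Euler equations studied in \cite{HLMT,HLN}.
Whether the numerical solutions do converge is known for few systems once shocks are present.
Compensated compactness applies to some systems of two equations \cite{DiP,DCL}.
BV bounds are available when the shock curves are straight lines \cite{LT,BJ}.
For the full Euler equations, convergence to measure-valued solutions holds under a priori bounds on the discrete unknowns \cite{FLM}.
For general systems and data of small total variation, solutions are constructed by random choice \cite{Glimm}, by front tracking or by vanishing viscosity \cite{BB}; see the survey \cite{Bre}.
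To our knowledge, the only finite volume scheme treated in this generality is the semi-discrete upwind scheme $h\dot u_j+f(u_j)-f(u_{j-1})=0$, for which Bianchini \cite{Bia} proved BV bounds, stability and convergence.
This is the closest earlier result.
It requires all the characteristic speeds to be positive, and the linearisation of this scheme at a constant state splits into monotone scalar schemes, which is not the case for staggered schemes.
On the negative side, the total variation of the Godunov and Lax-Friedrichs approximations may grow without bound at a fixed Courant number, because shocks resonate with the grid \cite{BJB,BBJ}.

\medskip
Our purpose is to show that, for small data and away from sonic states, a von Neumann analysis at a single constant state is sufficient for nonlinear stability and convergence.
This is Theorem \ref{th:main} below.
It covers any stencil, colocated or staggered unknowns, waves travelling in both directions, and numerical viscosities which do not commute with the Jacobian matrix of the flux.
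The numerical viscosity is of order $h$, so a given shock is spread over a bounded number of cells and the scheme does not approach a viscous equation as $h\to0$.
The result holds for semi-discrete schemes, and for explicit schemes under a CFL condition strengthened by one logarithm.
We do not treat fixed Courant numbers.

\medskip
The proofs in \cite{BB,Bia} decompose the solution along a centre manifold of travelling waves and use the maximum principle for each component.
We use neither tool.
The difference between a space translate and a time translate of the solution is factorised by an operator, whose spectral projections separate the wave families and whose functions interpolate the solution between grid points.
Each family is then measured by the $L^1$ norm of a local $L^2$ norm, which decreases, up to interaction terms, even if the scheme is not monotone.
We keep from \cite{Glimm,BB,Bia} the principle of quadratic interaction potentials; ours are versions of the transversal and area functionals of \cite{BB}, the latter written with an antisymmetric two-particle function in the spirit of \cite{KM}.
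The factorisation is a classical device for operator pencils \cite{Mar}.
The time discretisation is handled by embedding a near-identity map in a flow \cite{Nei,BG}, for which we use interpolating vector fields as Gelfreich and Vieiro do \cite{GV}.

\medskip
Section \ref{sec:main} states the result and reduces it to two lemmas on semi-discrete schemes.
The wave decomposition is built in Section \ref{sec:waves} and the two lemmas are proved in Section \ref{sec:stab}.
Section \ref{sec:appli} deals with a staggered scheme for the Euler equations.
The estimates with constant coefficients are gathered in the appendix.

\section{The general convergence result}\label{sec:main}

We consider the Cauchy problem
\begin{equation}\label{eq:cl}
\partial_t\bar u+\partial_xf(\bar u)=0,\qquad \bar u(0,\cdot)=\bar u_0,
\end{equation}
where $x\in\R$ and $\bar u\in\R^n$ is close to a reference state, which we take as the origin.
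For a sequence $y=(y_j)_{j\in\Z}$, let $(\sT y)_j=y_{j+1}$, $(Dy)_j=y_j-y_{j-1}$, $\|y\|_1=\sum_j|y_j|$ and $\TV(y)=\|Dy\|_1$.
We set
\[
\mathcal D(\delta)=\{y:\ \|y\|_\infty+\TV(y)\le\delta\}.
\]
With a space step $h$, a time step $\Delta t$ and $\nu=\Delta t/h$, the explicit scheme and the semi-discrete scheme read
\begin{align}
&u^{m+1}=u^m-\nu\,DF_\nu[u^m],\qquad F_\nu[u]_j=\mathsf F(\nu;u_{j-q},\dots,u_{j+q}),\label{eq:fd}\\
&h\,\dot u=-DF_0[u].\label{eq:sd}
\end{align}
In both cases, $u_h(t,x)$ is the associated function, constant on the cells $(jh,(j+1)h)$ and, for \eqref{eq:fd}, on the time steps.
A staggered scheme takes this form when the unknown located at the face $j+\frac12$ is given the index $j$.
The dependence on $\nu$ allows for Runge-Kutta and segregated time stepping.
We assume the following.
\begin{itemize}
\item[(H1)] $\mathsf F$ is real analytic near the origin and $\mathsf F(\nu;c,\dots,c)=f(c)$.
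\item[(H2)] The eigenvalues $\lambda_1,\dots,\lambda_n$ of $A=f'(0)$ are real, distinct and non-zero.
\item[(H3)] There is $\gamma>0$ such that, for $|\xi|\le\pi$, the eigenvalues of $-(1-e^{-i\xi})\sum_{l}e^{il\xi}\,\partial_{u_l}\mathsf F(0;0)$ have a real part at most $-\gamma\xi^2$.
\end{itemize}

We use two known results on \eqref{eq:cl}.
The vanishing viscosity limits form a Lipschitz semigroup, whose domain contains all the $L^1$ functions of small enough total variation \cite{BB}.
Every weak solution which is continuous from $[0,T]$ to $L^1$, takes its values in this domain and satisfies Liu's condition at its approximate jumps is a trajectory of this semigroup \cite[Theorem 1.1]{BDL}.
A jump $(u^-,u^+)$ of speed $\bar\sigma$ satisfies Liu's condition if $\sigma^\circ\ge\bar\sigma$ whenever $u^\circ$ lies between $u^-$ and $u^+$ on the Hugoniot curve of $u^-$, where $\sigma^\circ$ is the speed of the jump $(u^-,u^\circ)$.

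\begin{theorem}[Stability and convergence of dissipative schemes]\label{th:main}
Under \textup{(H1)--(H3)}, there exist $\delta_0,\nu_0,c_0,C>0$, depending only on $\mathsf F$, with the following property.
Let $T,h>0$, and consider either the scheme \eqref{eq:sd}, or the scheme \eqref{eq:fd} with
\begin{equation}\label{eq:cfl}
\nu\le\nu_0\quad\text{and}\quad\nu\,\ln(T/h)\le c_0.
\end{equation}
For data $u^0,v^0\in\mathcal D(\delta_0)$, the solutions exist and belong to $\mathcal D(C\delta_0)$ for $0\le t\le T$, and
\begin{equation}\label{eq:est}
\TV(u_h(t))\le C\,\TV(u^0),\qquad\|u_h(t)-v_h(t)\|_{L^1}\le C\,\|u_h(0)-v_h(0)\|_{L^1}+Ch.
\end{equation}
The term $Ch$ may be omitted for \eqref{eq:sd}.
If moreover $h\to0$ and $u_h(0)\to\bar u_0$ in $L^1_{\rm loc}$, with $\bar u_0\in L^1(\R)^n$, then $u_h(t)\to\bar u(t)$ in $L^1_{\rm loc}$, uniformly for $t\in[0,T]$, where $\bar u$ is the vanishing viscosity solution of \eqref{eq:cl}.
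\end{theorem}

Some comments on the assumptions are in order before the proof.

\begin{remark}[Dissipativity]
Assumption (H3) is the discrete counterpart of the strict stability of Majda and Pego \cite{MP}, and it restricts us to first order schemes.
Under (H2), it holds for the Rusanov flux with a constant positive coefficient, and for any flux whose linearisation is $A^+u_j+A^-u_{j+1}$, such as Roe's.
Analyticity is needed only near the reference state, where an upwind direction is in general fixed.
It excludes limiters.
\end{remark}

\begin{remark}[Resonances with the grid]
The examples of \cite{BJB,BBJ} indicate that the BV bound cannot be expected as $h\to0$ with $\nu$ fixed: the oscillations are produced by shocks whose speed is close to a rational multiple of $h/\Delta t$.
For \eqref{eq:sd}, the only resonant speed is zero, and (H2) excludes it.
We do not claim that the logarithm in \eqref{eq:cfl} is optimal.
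\end{remark}

We shall need fluxes with an infinite stencil.
Let $\mathfrak F(r)$ be the Banach space of power series in the components $u^{(i)}$ of $u$ and their translates,
\[
\phi[u]=\sum b\ \sT^{l_1}u^{(i_1)}\cdots\sT^{l_d}u^{(i_d)},\qquad b\in\mathbb C^n,\qquad\|\phi\|_r=\sum|b|\,r^d\,e^{\max(|l_1|,\dots,|l_d|)}<\infty.
\]
This norm is submultiplicative, and $\|\phi\circ\psi\|_{r'}\le\|\phi\|_r$ if each component of $\psi$ has a norm at most $r$ in $\mathfrak F(r')$.
We fix $r_0$ such that $F_\nu\in\mathfrak F(4r_0)$ and $\|F_\nu-F_0\|_{4r_0}\le C\nu$ for small $\nu$.
Let $\mathcal V$ be the set of the real $F\in\mathfrak F(r_0)$ such that $F[c]=f(c)$ on constant sequences and $\|F-F_0\|_{r_0}\le\varepsilon_0$, where $\varepsilon_0$ is given by Lemma \ref{lem:lin}.
For $F\in\mathcal V$, we denote by $\Phi_t$ the flow of
\begin{equation}\label{eq:ode}
\dot u=-DF[u].
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:main}]
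We rely on Lemmas \ref{lem:stab}, \ref{lem:liu} and \ref{lem:emb} below, and choose $\delta_0=\delta/(10C_1)$.
For \eqref{eq:sd}, the estimates follow from Lemma \ref{lem:stab} by rescaling the time, since $\lim_{j\to-\infty}u_j$ is conserved.

For \eqref{eq:fd}, let $F$ be given by Lemma \ref{lem:emb}, and suppose that $\TV(u^l)\le2C_1\TV(u^0)$ for $l<m$, with $m\nu\le T/h\le e^{c_0/\nu}$.
For small $\nu$, one step of \eqref{eq:fd} or of $\Phi_\nu$ at most doubles the total variation, so $u^{l+1}$ and $\Phi_\nu(u^l)$ belong to $\mathcal D(\delta)$.
A telescoping sum gives
\[
\|u^m-\Phi_{m\nu}(u^0)\|_1\le C_1\sum_{l<m}\|u^{l+1}-\Phi_\nu(u^l)\|_1\le\frac C\nu\,e^{-c_0/\nu}\,\TV(u^0)\le\frac{C_1}2\,\TV(u^0)
\]
if $\nu_0$ is small.
Hence $\TV(u^m)\le2C_1\TV(u^0)$, and the induction proceeds.
Thus $u_h$ stays within $Ch$, in $L^1$, of a semi-discrete solution with a flux in $\mathcal V$, and \eqref{eq:est} follows.

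It now suffices to prove convergence for semi-discrete solutions whose flux $F\in\mathcal V$ may depend on $h$.
They are bounded in BV and uniformly Lipschitz from $[0,T]$ to $L^1_{\rm loc}$, hence compact by Helly's theorem.
Since $\sum_j|F[u]_j-f(u_j)|\le C\,\TV(u)$, a summation by parts shows, as in \cite{LW,GHL}, that any limit $\bar u$ is a weak solution.
It is Lipschitz from $[0,T]$ to $L^1$ and has a small total variation.
Blowing up $\bar u$ at an approximate jump and extracting a diagonal sequence, we are in the situation of Lemma \ref{lem:liu}, so Liu's condition holds.
After reducing $\delta_0$ if necessary, \cite{BDL} identifies $\bar u$, and the whole family converges.
\end{proof}

\begin{lemma}[Stability]\label{lem:stab}
There exist $\delta\in(0,r_0)$ and $C_1\ge1$ such that, for $F\in\mathcal V$ and $u^0,v^0\in\mathcal D(\delta)$, the solutions of \eqref{eq:ode} are global and satisfy, for $t\ge0$,
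\[
\TV(\Phi_t(u^0))\le C_1\TV(u^0),\qquad\|\Phi_t(u^0)-\Phi_t(v^0)\|_1\le C_1\|u^0-v^0\|_1.
\]
\end{lemma}

\begin{lemma}[Admissibility]\label{lem:liu}
Let $\delta$ be small enough.
Consider solutions of \eqref{eq:ode}, with fluxes in $\mathcal V$ and data in $\mathcal D(\delta)$, indexed by a parameter $N\to\infty$.
Suppose that $u_{\lfloor Nx\rfloor}(Nt)$ converges in $L^1_{\rm loc}$, uniformly for $t\in[0,1]$, to the function equal to $u^-$ for $x<\bar\sigma t$ and to $u^+\neq u^-$ for $x>\bar\sigma t$.
Then this jump satisfies Liu's condition.
\end{lemma}

\begin{lemma}[Time discretisation]\label{lem:emb}
There exist $c_0,C>0$ such that, for each small $\nu>0$, some $F\in\mathcal V$ satisfies
\[
\|u-\nu DF_\nu[u]-\Phi_\nu(u)\|_1\le Ce^{-2c_0/\nu}\,\TV(u)\qquad\text{whenever }\|u\|_\infty\le r_0.
\]
\end{lemma}

\begin{proof}
Fix $\nu$.
For $\zeta\in\mathbb C$, let $\Psi_\zeta=\mathrm{id}-\zeta DF_\nu$ and $\mathcal C_\zeta\phi=\phi\circ\Psi_\zeta$.
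The composition estimate and Schwarz's lemma give $\|(\mathcal C_\zeta-1)\phi\|_{r-\rho}\le C|\zeta|\rho^{-1}\|\phi\|_r$ for $C|\zeta|\le\rho<r\le4r_0$.
We take $\rho=r_0/M$ with $M\in\N^*$.
There is then $c_1>0$ such that, for $|\zeta|\le c_1/M$,
\[
G_\zeta=\sum_{l=0}^{M-1}\frac{(-1)^l}{l+1}(\mathcal C_\zeta-1)^lF_\nu\quad\text{satisfies}\quad\|G_\zeta-F_\nu\|_{3r_0}\le CM|\zeta|,
\]
and the time-one map $\Theta_\zeta$ of the vector field $-\zeta DG_\zeta$ is holomorphic in $\zeta$ and bounded in $\mathfrak F(2r_0)$.
This vector field is $(\log\mathcal C_\zeta)\,\mathrm{id}+O(\zeta^{M+1})$.
As a formal series in $\zeta$, the logarithm of the automorphism $\mathcal C_\zeta$ is a derivation commuting with $\sT$, and its exponential is $\mathcal C_\zeta$.
Hence $\Theta_\zeta-\Psi_\zeta=O(\zeta^{M+1})$, and Schwarz's lemma gives $\|\Theta_\nu-\Psi_\nu\|_{2r_0}\le C(M\nu/c_1)^{M+1}$.

We choose $M=\lfloor\vartheta c_1/\nu\rfloor$ with $\vartheta<1$ small and fixed, and $F=G_\nu$.
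Since $\Psi_\zeta$ fixes the constants, $F[c]=f(c)$, so that $F\in\mathcal V$.
Finally, $\Phi_\nu-\Psi_\nu=\Theta_\nu-\Psi_\nu$ has a norm at most $Ce^{-2c_0/\nu}$ and vanishes on constants.
Its value at $j$ is therefore bounded by $Ce^{-2c_0/\nu}\sum_le^{-|l|}|u_{j+l}-u_j|$.
\end{proof}

\section{Decomposition of the discrete solution into waves}\label{sec:waves}

In this section and the next, $F\in\mathcal V$ and all the constants are uniform on $\mathcal V$.
A solution of \eqref{eq:ode} is a travelling wave of speed $1/s$ when $u_{j+1}(t)=u_j(t-s)$.
We construct an operator $\sS$, depending on the solution, which plays the role of the slowness $s$ for an arbitrary solution.

\medskip
For a small constant state $c$, let $a_c(\mu)$ be the symbol of $F'[c]$, obtained by replacing $\sT$ by $e^\mu$, and let $P_c=-DF'[c]$.
By Lemma \ref{lem:lin}, for small $\mu\in\mathbb C$, the matrix $a_c(\mu)$ has simple eigenvalues
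\[
\beta_k(\mu)=\lambda_k(c)-d_k\,\mu+O(\mu^2),\qquad d_k\ge\gamma/2,
\]
with eigenvectors $r_k(\mu)$; the dependence on $c$ is understood.
The \emph{slow modes} of the family $k$ are the solutions $e^{\mu(j-\beta_k(\mu)t)}\,r_k(\mu)$ of $\dot y=P_cy$, for $\mu$ near $0$.
We denote by $r_k$ and $l_k$ right and left eigenvectors of $A$ with $l_kr_k=1$.

Let $\lambda_*$ be the least distance between two of the numbers $0,\lambda_1,\dots,\lambda_n$.
Let $\varrho$ be such that the discs of radius $3\varrho$ centred at $0,1/\lambda_1,\dots,1/\lambda_n$ are disjoint.
We fix $\varepsilon\in(0,1/10)$ such that any operator within $\varepsilon$ of $A^{-1}$ has a bounded resolvent outside the discs of radius $\varrho$ centred at the $1/\lambda_k$.
We also require that, for $c$ small, $|\mu|\le2\varepsilon$ and any operator $X$ of norm at most $2\varepsilon$,
\begin{equation}\label{eq:eps}
\|\beta_k(X)-\lambda_k\|\le\lambda_*/8,\qquad\beta_k(X)-\beta_k(\mu)=(-d_k+B)(X-\mu)\ \text{ with }\|B\|\le d_k/4.
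\end{equation}

\medskip
A \emph{field} is a bounded function $y_j(t)$ of $j\in\Z$ and $t\in(-\infty,T]$.
For $\pi=(m,l)\in\N\times\Z$, let $|\pi|=m+|l|$ and $(\tau_\pi y)_j(t)=y_{j+l}(t-m)$.
Given $r>0$ and $\kappa_1\in(0,1)$, the series
\[
\mathcal X=\sum b\ (\tau_{\pi_1}u^{(i_1)})\cdots(\tau_{\pi_d}u^{(i_d)})\ \tau_{\pi_0},\qquad\|\mathcal X\|=\sum|b|\,r^d\,e^{\kappa_1\max(|\pi_0|,\dots,|\pi_d|)}<\infty,
\]
where the coefficients $b$ are $n\times n$ matrices, form a Banach algebra $\mathfrak A$ under composition.
Once a field $u$ with $\|u\|_\infty\le r$ is given, they act on fields as linear operators involving only past times.
Substituting a constant $c$ for $u$ is a homomorphism $\mathcal X\mapsto\mathcal X_c$, which we call \emph{freezing}.

Let $R=4(1+|A^{-1}|)$ and $K\in\N$.
If $r$ is small, solving \eqref{eq:ode} in $\mathfrak F(2r)$ defines $\Phi_s$ for complex $|s|\le\max(2R,K)$.
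For small $r$ and $\kappa_1$, the following operators thus belong to $\mathfrak A$:
\begin{gather*}
\cA=F'[u],\qquad\cG(s)=\Phi_s'[u]=\sum_{m\ge0}\cG_m\,s^m,\qquad\cQ=\tau_{(K,0)}\,\cG(K),\\
\bar\cA=\int_0^1F'[u-\theta Du]\,d\theta,\qquad\cA^s=\int_0^1F'[\theta\,\sT u+(1-\theta)\Phi_{-s}(u)]\,d\theta.
\end{gather*}
So does $\bar\cA^{-1}$, because $a_0(i\xi)$ is invertible for all $\xi$, by (H2) and Lemma \ref{lem:lin}.
We set
\[
w=-DF[u],\qquad e_s=\sT u-\Phi_{-s}(u),\qquad\cP(s)=\int_0^s\cG(-s')\,ds'-\sT\bar\cA^{-1}.
\]
Since $w=-\bar\cA Du$ and $\cG(s)w=-DF[\Phi_s(u)]=\partial_s\Phi_s(u)$, we have
\begin{equation}\label{eq:alg}
e_s=\cP(s)\,w,\qquad\sT w-\cG(-s)\,w=-D\cA^se_s.
\end{equation}

\begin{lemma}[The slowness operator]\label{lem:S}
One can choose $K$, $\kappa_1$ and $r$ so that $\|D\cQ\|\le\varepsilon$ and so that there exist $\sS,\mathcal M(s)\in\mathfrak A$, with $\sS$ real, $\|\sS-A^{-1}\|\le\varepsilon$ and $\|\mathcal M(s)-1\|\le\varepsilon$, which satisfy
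\begin{equation}\label{eq:fact}
\mathcal M(s)\,(s-\sS)=\cP(s)+(\cP(s)-s+A^{-1})(\cQ-1)\qquad\text{for }|s|\le R/2.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal H(s)=(\cP(s)-s+A^{-1})\,\cQ=\sum_m\mathcal H_ms^m$.
The part of degree $0$ in $u$ of $\cP(s)-s+A^{-1}$ is a convolution in $j$ whose symbol vanishes at $\mu=0$.
It is thus the product of $D$ by a bounded operator independent of $K$.
The part of degree $0$ of $D\cQ$ is $De^{KP_0}\tau_{(K,0)}$, and by Lemma \ref{lem:lin} its norm is at most $CK^{-1/2}$ once $\kappa_1$ is small.
The parts of higher degree tend to $0$ with $r$.
Choosing successively $K$, $\kappa_1$ and $r$, and using Cauchy's estimate on $|s|=2R$, we obtain $\|D\cQ\|\le\varepsilon$ and $\sum_m\|\mathcal H_m\|R^m\le\varepsilon$.

The map $\sS\mapsto A^{-1}-\sum_m\mathcal H_m\sS^m$ is then a contraction of the ball of radius $\varepsilon$ centred at $A^{-1}$.
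Let $\sS$ be its fixed point.
The right-hand side of \eqref{eq:fact} equals $s-A^{-1}+\mathcal H(s)=s-\sS+\sum_m\mathcal H_m(s^m-\sS^m)$, and we take $\mathcal M(s)=1+\sum_m\mathcal H_m\sum_{i<m}s^i\sS^{m-1-i}$.
\end{proof}

Let $\Pi_k$ be the Riesz projection of $\sS$ around $1/\lambda_k$, so that $\sum_k\Pi_k=1$.
For $\theta\in[0,1]$, we define
\[
\cT_\theta=\sum_m\cG_m\,(-\theta\sS)^m,\qquad\cI_\theta=\cT_\theta+\theta\,(\sT-\cT_1),\qquad X_c=-\log(1-D\cQ_c).
\]
Note that $\cI_0=1$, $\cI_1=\sT$ and $\|X_c\|\le2\varepsilon$.
On a slow mode of the family $k$, $\cQ_c$ acts as $1$ and $\cP_c(s)$ acts as $(e^{s\mu\beta_k}-e^\mu)/(\mu\beta_k)$, which vanishes for $s=1/\beta_k(\mu)$.
By \eqref{eq:fact}, the frozen operators therefore act on this mode as the following scalars:
\begin{equation}\label{eq:modes}
\sS\to1/\beta_k(\mu),\qquad\Pi_i\to\delta_{ik},\qquad\cT_\theta\to e^{\theta\mu},\qquad\cI_\theta\to e^{\theta\mu},\qquad X_c\to\mu.
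\end{equation}

\medskip
Now let $u$ be a solution of \eqref{eq:ode} on $[0,T]$ with $u(0)\in\mathcal D(\delta)$.
Let $L=\partial_t+D\cA$, and let $z$ solve $Lz=0$ with $\|z(0)\|_1=\delta$.
We assume a priori that
\begin{equation}\label{eq:boot}
\|u(t)\|_\infty+\|w(t)\|_1+\|z(t)\|_1\le\eta:=\delta^{3/4}\qquad\text{on }[0,T].
\end{equation}
The number $\delta$ will be chosen last, and no constant depends on $\delta$ or $T$.
We extend $u$ and $z$, and hence $w$ and $e_s$, by their initial values for $t<0$.

Let $\kappa=\kappa_2/4$, where $\kappa_2\le\kappa_1$ is given by Lemma \ref{lem:div}.
The \emph{window} of a field $y$ at $(t,j)$ is the function $(t',l)\mapsto y_{j+l}(t-t')$ on $\R_+\times\Z$.
We measure it by two Hilbert norms, which are functions of $(t,j)\in[0,T]\times\Z$:
\[
|y|_*^2=\int_0^\infty\sum_le^{-2\kappa(t'+|l|)}|y_{j+l}(t-t')|^2\,dt',\qquad|y|_\circ^2=\int_0^\infty\sum_le^{-4\kappa(t'+|l|)}|y_{j+l}(t-t')|^2\,dt'.
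\]
Let $H$ be the real Hilbert space associated with $|\cdot|_\circ$.
An element $\mathcal X$ of $\mathfrak A$ acts on windows with a norm at most $\|\mathcal X\|$, for both norms.

For $t>K$, we have
\begin{equation}\label{eq:dyn}
Lw=Lz=0,\qquad\cQ w=w,\qquad\dot e_s=-D\cA^se_s,\qquad\partial_t(\cG(s)w)=\cG'(s)w.
\end{equation}
Let $b_j=|Du_j(0)|+|z_j(0)|$.
For $t\le K$, Gronwall's lemma bounds the defects in \eqref{eq:dyn}, and the time derivative of $\cQ w-w$, by $C\sum_le^{-\kappa_1|l|/2}\,b_{j+l}$.
Their norms $|\cdot|_*$ are thus at most $CI$, where
\[
I(t,j)=e^{-\kappa t}\sum_le^{-\kappa|l|}\,b_{j+l}>0.
\]
We refer to these defects as \emph{initial terms}.
Gronwall's lemma on unit time intervals also gives $\sum_j(|w|_*+|z|_*)\le C\eta$, with $C\delta$ in place of $C\eta$ at $t=0$.

We say that $\cE=\cE_0+\partial_t\cE_1$, with $\cE_0,\cE_1\in\mathfrak A$, is \emph{null at $c$} if its frozen version annihilates the slow modes of all the families.

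\begin{lemma}[Freezing]\label{lem:freeze}
Fix $(t,j)$, let $c=u_j(t)$, and let $\mathcal R(y)=\min(\eta\,|y|_\circ,\ |w|_*|y|_*)$.
Then $|(\mathcal X-\mathcal X_c)y|_\circ\le C\|\mathcal X\|\,\mathcal R(y)$ for $\mathcal X\in\mathfrak A$.
If $\cE$ is null at $c$ and $y$ is Lipschitz in time, then
\[
|\cE y|_\circ\le C\,(\|\cE_0\|+\|\cE_1\|)\,(\mathcal R(y)+|Ly|_\circ).
\]
\end{lemma}

\begin{proof}
Since $|\dot w|_*\le C|w|_*$, Sobolev's inequality in time gives $|w_{j+l}(t-t')|\le Ce^{\kappa(t'+|l|)}|w|_*$.
As $|\dot u|\le|w|$ and $Du=-\bar\cA^{-1}w$, we get
\[
|u_{j+l}(t-t')-c|+|\dot u_{j+l}(t-t')|\le C\min\bigl(\eta,\ e^{\kappa(t'+|l|)}|w|_*\bigr).
\]
We insert this bound in each monomial, using $\eta\le r/2$ and $2\kappa\le\kappa_1$.
This proves the first claim, and also $|[\partial_t,\mathcal X]y|_\circ\le C\|\mathcal X\|\mathcal R(y)$.
Next, $\cE y=\mathcal Xy+[\partial_t,\cE_1]y+\cE_1Ly$ with $\mathcal X=\cE_0-\cE_1D\cA$.
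The operator $\mathcal X_c$ annihilates the slow modes, so Lemma \ref{lem:div} gives $|\mathcal X_cy|_\circ\le C\|\mathcal X\|\,|\dot y-P_cy|_\circ\le C\|\mathcal X\|(|Ly|_\circ+\mathcal R(y))$.
\end{proof}

The error $|w|_*|y|_*$ is not integrable in time along a shock.
For the operators that we need, it can be replaced by a quantity which vanishes on travelling waves.
Let $(z^1,z^2,z^3)=(w,\sS w,z)$ and
\[
\Lambda=\sum_{a<b}|z^a\wedge z^b|_*,\qquad E_0=\Lambda+I+|z|_*\sqrt I.
\]
Here $y\wedge y'=y\otimes y'-y'\otimes y$ is taken in the tensor square of the space of windows.
Its norm is $\sqrt2$ times the area of the parallelogram spanned by $y$ and $y'$.

\begin{lemma}[Commutation up to interactions]\label{lem:comm}
Let $y$ be $\Pi_kz^a$ or $\sS^{-1}\Pi_kz^a$.
Then, at each point $(t,j)$ and for $\theta\in[0,1]$,
\begin{equation}\label{eq:comm}
|Ly|_\circ+|\partial_t(\cI_\theta y)+(\partial_\theta\cI_\theta)\,\sS^{-1}y|_\circ\le CE_0.
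\end{equation}
Moreover, there is a real number $s=s(t,j)$, $|s|\le R/2$, independent of $k$ and $a$, such that
\begin{equation}\label{eq:par}
|w|_*\,|(s-\sS)y|_*+|w\wedge y|_*\le C\Lambda.
\end{equation}
\end{lemma}

\begin{proof}
Fix the point.
If $|w|_*>0$, choose the constants $s$ and $b$ so that $(s-\sS)w$ and $z'=z-bw$ are orthogonal to $w$ for $|\cdot|_*$; otherwise take $s=b=0$.
Then $|s|\le\|\sS\|\le R/2$ and
\begin{equation}\label{eq:areas}
(1+|b|)\,|w|_*\,|(s-\sS)w|_*+|w|_*\,|z'|_*\le C\Lambda.
\end{equation}
Indeed, the term containing $b$ is at most the area spanned by $z$ and $(s-\sS)w$.

Let $g(\sS)=\Pi_k\sS^m$ with $|m|\le2$.
Put $g(s)=s^m$ if $|s-1/\lambda_k|\le2\varrho$, and $g(s)=0$ otherwise.
The holomorphic functional calculus and the series defining $\cT_\theta$ give
\begin{equation}\label{eq:divis}
g(\sS)=g(s)+\mathcal U_1(s-\sS),\quad\cT_\theta=\cG(-\theta s)+\mathcal U_2(s-\sS),\quad(\partial_\theta\cT_\theta)\sS^{-1}=-\cG'(-\theta s)+\mathcal U_3(s-\sS),
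\end{equation}
with $\mathcal U_i$ bounded in $\mathfrak A$.
The first identity and \eqref{eq:areas} yield \eqref{eq:par}.

To prove \eqref{eq:comm}, it suffices to bound $|\cE w|_\circ$ and $|\cE z|_\circ$ by $CE_0$ when $\cE$ is one of
\[
L\,g(\sS),\qquad(\sT-\cT_1)\,g(\sS),\qquad\partial_t(\sT-\cT_1)\,g(\sS),\qquad\bigl(\partial_t\cT_\theta+(\partial_\theta\cT_\theta)\sS^{-1}\bigr)\,g(\sS),
\]
where products with $\partial_t$ are compositions.
These operators are null by \eqref{eq:modes}.
We insert \eqref{eq:divis} in $\cE w$.
By \eqref{eq:alg} and \eqref{eq:dyn}, the terms without the factor $s-\sS$ cancel, or reduce to $-g(s)D\cA^se_s$ or its time derivative.
In the other terms we use $(s-\sS)w=\mathcal M(s)^{-1}e_s$, which follows from \eqref{eq:alg}, \eqref{eq:fact} and $\cQ w=w$.
Thus, up to initial terms,
\begin{equation}\label{eq:EY}
\cE w=\mathcal Ye_s,\qquad\mathcal Y=\mathcal Y_0+\partial_t\mathcal Y_1,\qquad\|\mathcal Y_0\|+\|\mathcal Y_1\|\le C.
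\end{equation}

The operator $\mathcal Y$ is null as well.
Indeed, let $v$ be a slow mode of a family $i$.
The relations \eqref{eq:alg} and \eqref{eq:dyn} hold exactly for the frozen operators, with $w$ replaced by $\dot v$ and $e_s$ by $(e^\mu-e^{s\mu\beta_i(\mu)})\,v$.
Hence so does \eqref{eq:EY}, and $(e^\mu-e^{s\mu\beta_i(\mu)})\,\mathcal Y_cv=0$.
The scalar factor has isolated zeros because $d_i\ne0$, so $\mathcal Y_cv=0$.

Up to initial terms, $Le_s=D(\cA-\cA^s)e_s$, and $\cA$ and $\cA^s$ have the same frozen version.
Since $|e_s|_*\le C(|(s-\sS)w|_*+I)$, Lemma \ref{lem:freeze} applied to $\mathcal Y$ gives
\[
|\cE w|_\circ\le C\,(|w|_*\,|(s-\sS)w|_*+I)\le CE_0.
\]
If $|w|_*^2\le I$, the same lemma gives $|\cE z|_\circ\le C(|z|_*\sqrt I+I)$.
Otherwise we write $\cE z=b\,\cE w+\cE z'$ and apply the lemma to $z'$.
By \eqref{eq:areas}, $|\cE z|_\circ\le C(\Lambda+I+|b|I)$, and $|b|I\le|z|_*I/|w|_*\le|z|_*\sqrt I$.
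\end{proof}

\section{Stability and admissibility}\label{sec:stab}

We keep the setting \eqref{eq:boot}.
For $(t,x)\in[0,T]\times\R$, let
\[
E(t,x)=\sup_{t'\in[0,T],\,j\in\Z}e^{-|t-t'|-|x-j|}\,E_0(t',j),\qquad\sE=\delta+\int_0^T\!\!\int_\R E\,dx\,dt.
\]
The function $E$ is positive, and its partial derivatives are bounded by $E$.
By the form of the weights, $E_0(t,j)\le CE_0(t',j)$ for $t\le t'\le t+2$.
As $\eta^2+\eta\sqrt\delta\le2\delta$, this gives
\begin{equation}\label{eq:E}
\int_\R E(t,x)\,dx\le C\delta,\qquad\sE\le C\delta+C\int_0^T\sum_j\Lambda\,dt.
\end{equation}

We now interpolate each wave family between the grid points.
Fix $k$, a real Hilbert space $\K$ and $\alpha\in\K^3\setminus\{0\}$, and let $y=\sum_a\Pi_kz^a\otimes\alpha_a$.
For $x=j+\theta$ with $\theta\in[0,1]$, we define two vectors of $(H\oplus\R^3)\otimes\K$:
\[
Z(t,x)=\bigl(\cI_\theta y,\ E(t,x)\,\alpha\bigr),\qquad J(t,x)=\bigl(\cI_\theta\sS^{-1}y,\ 0\bigr),
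\]
where the first components are the windows at $(t,j)$.
Since $\cI_0=1$ and $\cI_1=\sT$, $Z$ and $J$ are Lipschitz in $(t,x)$.
They are linear in $\alpha$.
With $\perp$ denoting the component orthogonal to $Z$, we set
\[
p=|Z|>0,\qquad J=\sigma Z+J^\perp,\qquad\fd=|J^\perp|^2/p.
\]
Thus $p$ is a density of waves, $\sigma$ is their speed and $\fd$ will be a dissipation rate.
By homogeneity, we take $|\alpha|=1$ in the computations.
Lemma \ref{lem:comm} gives
\begin{equation}\label{eq:cons}
|\partial_tZ+\partial_xJ|\le CE,\qquad|w|_*\,|J^\perp|\le CE.
\end{equation}
For the second bound, note that $|sJ-Z|\le C(|(s-\sS)y|_\circ+E)$, which suffices if $2|s|\,\|\sS^{-1}\|\ge1$.
Otherwise $s-\sS$ has a bounded inverse and $|J|\le C|(s-\sS)y|_\circ$.

At a given point, let $c=u_j(t)$ and $X=X_c$, extended by $0$ on $\R^3$.
The operator $\cI_\theta-e^{\theta X}$ is null at $c$ and $\|e^{\theta X}-1\|\le1/4$.
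For small $\eta$, Lemma \ref{lem:freeze} thus gives $|y'|_\circ\le2|\cI_\theta y'|_\circ+C|Ly'|_\circ$ for any Lipschitz field $y'$.
Hence, for any bounded real number $\sigma'$,
\begin{equation}\label{eq:equiv}
|y|_\circ+|J|+|\partial_xZ|+|\partial_xJ|\le Cp\le C'(|y|_\circ+E),\qquad|(\sS^{-1}-\sigma')y|_\circ\le C(|J-\sigma'Z|+E).
\end{equation}
In particular $\sigma$ is bounded.
Since $y=\Pi_ky$, \eqref{eq:modes} and Lemma \ref{lem:freeze} also give
\begin{equation}\label{eq:disp}
|\partial_xZ-XZ|+|J-\beta_k(X)Z|+|\partial_tZ+\beta_k(X)XZ|\le\sR:=C(\mathcal R(y)+E),
\end{equation}
and $\sR\le C(\eta p+E)$.
Write $XZ=\mu Z+Y$ with $Y\perp Z$, so that $|\mu|\le2\varepsilon$.
By \eqref{eq:eps}, $\beta_k(X)Z=\beta_k(\mu)Z-d_kY+BY$.
We deduce that $|Y|\le C(|J^\perp|+\sR)$ and that
\begin{gather}
\bigl|d_k(\partial_xZ)^\perp+J^\perp\bigr|\le\tfrac13|J^\perp|+C\sR,\qquad|\sigma-\lambda_k|\,p\le\tfrac14\lambda_*\,p+CE,\label{eq:fick}\\
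|\partial_xp-\mu p|+|\lambda_k-\sigma-\tilde d\mu|\,p\le C(|J^\perp|+\eta p+E)\quad\text{for some }\tilde d\in[\tfrac34d_k,\tfrac54d_k].\label{eq:slope}
\end{gather}

The next lemma says that the windows are almost constant, up to an error controlled by the dissipation.
We identify $r_k$ with a constant window.

\begin{lemma}[Flatness]\label{lem:flat}
Let $\varepsilon_1>0$.
If $\delta$ is small enough, there is a function $\fb\ge0$ such that, with $C$ depending on $\varepsilon_1$,
\[
|\partial_tZ|+|\partial_xZ|+\dist(Z,\,r_k\otimes\K)\le\varepsilon_1p+\fb,\qquad\int_\R\fb\,dx\le C\int_\R(\fd+E|\alpha|)\,dx.
\]
\end{lemma}

\begin{proof}
The left-hand side is at most $C(|XZ|+\eta p+E)$.
For the derivatives, this is \eqref{eq:disp}.
For the distance, note that $|Xy|_\circ$, $|Z-(y,0)|$, $|Dy|_\circ$ and $|\dot y|_\circ$ obey this bound, because $\cI_\theta-e^{\theta X}$, $D-1+e^{-X}$ and $(\partial_t+\beta_k(X)X)\Pi_k$ are null.
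Poincar\'e's inequality for the exponential weight provides a constant $y^0$ with $|y-y^0|_\circ\le C(|Dy|_\circ+|\dot y|_\circ)$.
It remains to observe that $y=\Pi_ky$, and that $\Pi_k$ is within $C\eta$ of its version frozen at $0$, which maps $y^0$ into $r_k\otimes\K$.

Let $\chi=\lambda_k-\sigma$ and $\chi_+=\max(|\chi|-\varepsilon_2,0)$, with $\varepsilon_2>0$.
By \eqref{eq:slope},
\[
|XZ|\le C(|\chi|p+|J^\perp|+\eta p+E)\le C(\varepsilon_2+\eta)\,p+C\varepsilon_2^{-1}(\chi_+^2\,p+\fd)+CE.
\]
We fix $\varepsilon_2$ small with respect to $\varepsilon_1$, and take for $\fb$ a multiple of $\chi_+^2p+\fd+E$.
We have to bound $\int\chi_+^2p\,dx$.
Differentiating $\sigma=\langle J,Z\rangle/p^2$ gives
\[
p^2\,\partial_x\sigma=\langle\partial_xJ-\sigma\,\partial_xZ,\,Z\rangle+\langle J^\perp,\partial_xZ\rangle.
\]
The first component of $\partial_xJ-\sigma\partial_xZ$ is $(\partial_\theta\cI_\theta)(\sS^{-1}-\sigma)y$, so \eqref{eq:equiv} yields $p\,|\partial_x\sigma|\le C(|J^\perp|+E)$.
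We now expand $\int\partial_x(\mathrm{sign}(\chi)\,\chi_+^2\,p)\,dx=0$ and use \eqref{eq:slope}:
\[
\int_\R\chi_+^2\,(|\chi|-C\eta)\,p\,dx\le C\int_\R\chi_+\,(|J^\perp|+E)\,dx.
\]
If $C\eta\le\varepsilon_2/2$, the Cauchy-Schwarz inequality concludes the proof.
\end{proof}

We fix $\varepsilon_1\le\min(1/10,\kappa/8)$, small enough for \eqref{eq:growth} below to hold.

\begin{lemma}[Dissipation]\label{lem:diss}
There exist $c_2>0$ and a function $\tilde E\ge E$, independent of $k$, $\K$ and $\alpha$, such that $\int_0^T\!\int_\R\tilde E\le C\sE$ and
\begin{equation}\label{eq:diss}
\partial_tp+\partial_x(\sigma p)+c_2\,\fd\le C\tilde E\,|\alpha|.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:cons} and \eqref{eq:fick},
\begin{equation}\label{eq:diss0}
\partial_tp+\partial_x(\sigma p)\le\frac{\langle(\partial_xZ)^\perp,J^\perp\rangle}p+CE\le-c_2\,\fd+C\,\frac{|w|_*\,|y|_*\,|J^\perp|}p+CE.
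\end{equation}
To use the second bound of \eqref{eq:cons}, we must replace $|y|_*$ by $|y|_\circ$.
Let $p^w$, $\fb^w$ and $\fd^w$ be the sums over $k$ of $p$, $\fb$ and $\fd$, for $\K=\R$ and $\alpha=(1,0,0)$.
Cutting the window into unit time intervals, we get
\[
|w|_*(t,j)\le C\sum_{0\le m\le t}\ \sum_le^{-\kappa(m+|l|)}\,p^w(t-m,x+l)+CI(t,j).
\]
By Lemma \ref{lem:flat} and Gronwall's lemma, $p^w(t-m,x+l)\le e^{\varepsilon_1(m+|l|)}\bigl(p^w(t,x)+\int\fb^w\bigr)$, where the integral is taken along the broken line through $(t,x)$, $(t-m,x)$ and $(t-m,x+l)$.
Therefore
\[
|w|_*\le C|w|_\circ+\mathfrak B,\qquad\text{where }\mathfrak B\ge0\text{ and }\iint\mathfrak B\le C\iint\fd^w+C\sE.
\]
Measuring $w\otimes y=y\otimes w+w\wedge y$ with $|\cdot|_\circ$ on the first factor and $|\cdot|_*$ on the second, we obtain from \eqref{eq:par} that $|w|_\circ|y|_*\le|y|_\circ|w|_*+C\Lambda$.
Since $|y|_*\le C\eta$, it follows that
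\[
|w|_*\,|y|_*\le C\,(|w|_*\,p+E+\eta\,\mathfrak B).
\]
With \eqref{eq:cons} and \eqref{eq:diss0}, this proves \eqref{eq:diss} for $\tilde E=E+\eta\mathfrak B$.
Integrating \eqref{eq:diss} for $\alpha=(1,0,0)$ gives $\iint\fd^w\le C\sE+C\eta\iint\fd^w$.
This integral is finite since $\fd\le Cp$.
It is thus at most $C\sE$ for small $\delta$, and the bound on $\tilde E$ follows.
\end{proof}

\begin{lemma}[Interactions]\label{lem:inter}
We have $\int_0^T\sum_j\Lambda\,dt\le C\eta\,\sE$.
\end{lemma}

\begin{proof}
Let $p_k$ and $\sigma_k$ correspond to the family $k$, to $\K=\R^3$ and to the canonical basis $(\alpha_a)$.
Then $\int p_k\,dx\le C\eta$, with $C\delta$ in place of $C\eta$ at $t=0$.

\smallskip
\emph{Different families.}
Let $\lambda_i<\lambda_k$ and $\psi(x)=\int_{-\infty}^xe^{-\varepsilon_1|x'|}dx'$.
We differentiate $\iint\psi(x-x')\,p_i(x)\,p_k(x')\,dx\,dx'$ in time.
By \eqref{eq:diss} and the second bound of \eqref{eq:fick},
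\begin{equation}\label{eq:trans}
\int_0^T\!\!\iint e^{-\varepsilon_1|x-x'|}\,p_i(t,x)\,p_k(t,x')\,dx\,dx'\,dt\le C\eta\,\sE.
\end{equation}

\smallskip
\emph{Same family.}
Fix $k$ and $a<b$.
Let $Z^a\in H\oplus\R^3$ correspond to $\K=\R$ and to the $a$-th basis vector $\alpha$, and let
\[
\Omega(t,x,x')=Z^a(t,x)\otimes Z^b(t,x')-Z^b(t,x)\otimes Z^a(t,x').
\]
When the second factors are held fixed, $\Omega$ is a vector $Z$ as above, with $\K=H\oplus\R^3$ and $0<|\alpha|\le p_k(t,x')$.
The same is true when the first factors are held fixed.
By the chain rule, $\partial_t|\Omega|$ is the sum of two terms, each of which obeys \eqref{eq:diss}.
We integrate in $(t,x,x')$ and apply Lemma \ref{lem:flat} in the variable $x$.
This provides $\fb(t,x,x')$ such that
\[
|\partial_x\Omega|+\dist(\Omega,\,r_k\otimes\K)\le\varepsilon_1|\Omega|+\fb,\qquad\iiint\fb\le C\eta\,\sE.
\]
Fix $t$ and $x'$, and let $\Omega_0=\Omega(t,x',x')$ and $B=\int\fb\,dx$.
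Gronwall's lemma gives $|\Omega|\le e^{\varepsilon_1|x-x'|}(|\Omega_0|+B)$.
The tensor $\Omega_0$ is antisymmetric, so its distance to $r_k\otimes\K$ is at least $|\Omega_0|/\sqrt2$.
Integrating the last display over $x\in[x',x'+1]$, we get $|\Omega_0|/\sqrt2\le3\varepsilon_1(|\Omega_0|+B)+B$.
Hence $|\Omega_0|\le CB$, and
\begin{equation}\label{eq:same}
\int_0^T\!\!\iint e^{-2\varepsilon_1|x-x'|}\,|\Omega|\,dx\,dx'\,dt\le C\eta\,\sE.
\end{equation}

\smallskip
\emph{Conclusion.}
Let $z^a(t,j)\in H$ denote the window of $z^a$, and let
\[
W(t,j;t',j')=\bigl|z^a(t,j)\otimes z^b(t',j')-z^b(t,j)\otimes z^a(t',j')\bigr|.
\]
By \eqref{eq:equiv}, $p_k$ and $|\Omega|$ vary by a bounded factor over a unit length.
Since $\cI_0=1$ and $\sum_k\Pi_k=1$, \eqref{eq:trans} and \eqref{eq:same} yield
\begin{equation}\label{eq:eqtime}
\int_0^T\sum_{j,j'}e^{-2\varepsilon_1|j-j'|}\,W(t,j;t,j')\,dt\le C\eta\,\sE.
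\end{equation}
To treat different times, fix $(t',j')$ and let $V(t)^2=\sum_je^{-4\varepsilon_1|j-j'|}\,W(t,j;t',j')^2$.
We have $W=|\omega|_\circ$ for the field $\omega=z^a\otimes z^b(t',j')-z^b\otimes z^a(t',j')$, and \eqref{eq:comm} gives $|\dot\omega-P_0\omega|_\circ\le C\eta(|\omega|_\circ+E)$.
The semigroup $e^{tP_0}$ is bounded on $\ell^2$, and conjugation by the weight changes $P_0$ by $O(\varepsilon_1)$.
For small $\varepsilon_1$ and $\eta$, Duhamel's formula thus gives, for $t\ge t'$,
\begin{equation}\label{eq:growth}
V(t)\le Ce^{\kappa(t-t')/2}\Bigl(V(t')+\eta\int_{t'}^t\sum_je^{-2\varepsilon_1|j-j'|}E(t'',j)\,dt''\Bigr).
\end{equation}
Finally, we cut both factors of $z^a\wedge z^b$ into unit time intervals.
The negative times contribute at most $C\eta I$, so that
\[
\int_0^T\sum_j|z^a\wedge z^b|_*\,dt\le C\eta\delta+C\sum_{0\le m\le T}e^{-\kappa m}\int_0^{T-m}\sum_{j,j'}e^{-\kappa|j-j'|/2}\,W(t'+m,j;t',j')\,dt'.
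\]
The sum over $j$ on the right is at most $CV(t'+m)$, and we conclude by \eqref{eq:growth} and \eqref{eq:eqtime}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:stab}]
By \eqref{eq:E} and Lemma \ref{lem:inter}, $\sE\le C\delta+C\eta\sE$, so $\sE\le C\delta$ for small $\delta$.
Lemma \ref{lem:diss} then gives $\int p_k(t,x)\,dx\le C\delta$.
By \eqref{eq:equiv} and Sobolev's inequality in time, $\|w(t)\|_1+\|z(t)\|_1\le C\delta$.
Since $Du=-\bar\cA^{-1}w$ and $\lim_{j\to-\infty}u_j$ is conserved, we also have $\|u(t)\|_\infty\le C\delta$.
For small $\delta$, this improves \eqref{eq:boot} by a factor two.
By continuity, the solution is global and \eqref{eq:boot} holds for all $T$.

By linearity, every $\ell^1$ solution of $Lz=0$ therefore satisfies $\|z(t)\|_1\le C\|z(0)\|_1$.
The choice $z=w$ gives the BV bound.
The choice $z=\partial_\theta\Phi_t(\theta u^0+(1-\theta)v^0)$, integrated over $\theta\in[0,1]$, gives the stability estimate.
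\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:liu}]
The limit is a weak solution, so the jump belongs to some family $k$ and $\bar\sigma=\lambda_k+O(\eta)$.
Let $s=1/\bar\sigma$.
We choose $\ell\to\infty$ with $\ell=o(N)$ such that, for all $t\le N$, the mean of $|u_j(t)-u^\pm|$ over $0<\pm(j-\bar\sigma t)<\ell$ tends to zero, uniformly in $t$.
Let $\Sigma$ be the strip $|x-\bar\sigma t|\le3\ell$, $0\le t\le N$.

\smallskip
\emph{The shock layer is almost a travelling wave.}
We use the above construction with $T=N$ and any $z$.
Fix a family $i$, and let the superscripts $1$ and $2$ refer to $y=\Pi_iw$ and $y=\Pi_i\sS w$.
By Lemma \ref{lem:diss}, $\fd^a$ and $\partial_tp^a+\partial_x(\sigma^ap^a)$ are bounded in $L^1((0,N)\times\R)$; for the latter, both its positive part and its integral are bounded.
Testing it against $x-\bar\sigma t$ truncated at $\pm3\ell$, we get
\[
\iint_\Sigma(\sigma^a-\bar\sigma)\,p^a=O(\ell),\qquad a=1,2.
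\]
Let $\rho=|J^{2,\perp}|+E$, so that $\iint\rho=O(\sqrt N)$.
Since $J^2=Z^1+O(E)$, \eqref{eq:fick} gives $p^1=\pm\sigma^2p^2+O(\rho)$, with the sign of $\lambda_i$.
By \eqref{eq:equiv}, $|(\sS^{-1}-\sigma^2)\Pi_i\sS w|_\circ\le C\rho$.
Applying $\sS^{-1}$, we get $J^1=\sigma^2Z^1+O(\rho)$, and so $\sigma^1p^1=\sigma^2p^1+O(\rho)$.
Therefore
\[
|\sigma^2-\bar\sigma|^2\,p^2=\pm(\sigma^1-\bar\sigma)\,p^1-\bar\sigma\,(\sigma^2-\bar\sigma)\,p^2+O(\rho),
\]
and the integral of this quantity over $\Sigma$ is $o(N)$.
By the Cauchy-Schwarz inequality and \eqref{eq:equiv}, the same holds for $|(s-\sS)\Pi_iw|_\circ$, for every $i$, and hence for $|e_s|_\circ$.
We may thus select a time $t$ at which $\sum_{|j-\bar\sigma t|\le2\ell}|(e_s)_j|\to0$.

Now $e_s=D\mathcal N[u]$, where $\mathcal N[u]=\sT u-\int_0^sF[\Phi_{-s'}(u)]\,ds'$.
By the choice of $\ell$, it follows that $\mathcal N[u]_j=\mathcal N[u^-]+o(1)$ at this time, uniformly for $|j-\bar\sigma t|\le2\ell$.

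\smallskip
\emph{The sign of the slope.}
Let $u^\circ$ lie strictly between $u^-$ and $u^+$ on the Hugoniot curve, and let $y=u(t)-u^\circ$.
There is $j_0$, with $|j_0-\bar\sigma t|\le\ell$, such that $l_ky$ changes sign, in the wide sense, between $j_0-1$ and $j_0$, and such that $l_k(Dy)_{j_0}$ has the sign of $l_k(u^\circ-u^-)$.
Let $\vartheta=(\sigma^\circ-\bar\sigma)\,l_k(u^\circ-u^-)$.
Since $\mathcal N[c]=c-sf(c)$,
\[
\mathcal N[u^-]-\mathcal N[u^\circ]=s\,(\sigma^\circ-\bar\sigma)(u^\circ-u^-)=\vartheta\,r_k/\lambda_k+O(\eta|\vartheta|).
\]
Let $\mathcal N_0$ be the derivative of $\mathcal N$ at $u=0$ for the value $s=1/\lambda_k$.
Its symbol is
\[
\mathcal N_0(\mu)=\bigl(e^\mu-e^{-P_0(\mu)/\lambda_k}\bigr)/(1-e^{-\mu}).
\]
By Lemma \ref{lem:lin}, it is invertible for $\mu=i\xi$, $0<|\xi|\le\pi$.
Near $\mu=0$, its $k$-th eigenvalue is $d_k\mu/\lambda_k+O(\mu^2)$ and the others do not vanish.
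Hence $(1-e^{-\mu})\,\mathcal N_0^{-1}$ and $(1-r_kl_k)\,\mathcal N_0^{-1}$ are holomorphic and bounded in a strip $|\mathrm{Re}\,\mu|\le2\kappa'$, and the first one equals $\lambda_kr_kl_k/d_k$ at $\mu=0$.

In the norm $\|y\|=\sup_je^{-\kappa'|j-j_0|}|y_j|$, we deduce that $\|Dy\|+\|(1-r_kl_k)y\|\le C\|\mathcal N_0y\|$.
Owing to the change of sign at $j_0$, $\|y\|\le C\|\mathcal N_0y\|$.
On the other hand,
\[
\|\mathcal N_0y-\vartheta\,r_k/\lambda_k\|\le C\eta\,(\|y\|+|\vartheta|)+o(1).
\]
Thus $\|y\|\le C|\vartheta|+o(1)$, and $l_k(Dy)_{j_0}=\vartheta/d_k+O(\eta|\vartheta|)+o(1)$.
In view of the sign of the left-hand side, this forces $\sigma^\circ\ge\bar\sigma$.
\end{proof}

\section{Application to a staggered scheme for the Euler equations}\label{sec:appli}

We consider the Euler equations for a perfect gas with adiabatic exponent $\Gamma>1$:
\begin{equation}\label{eq:euler}
\partial_t\bar\rho+\partial_x(\bar\rho\bar v)=0,\qquad\partial_t(\bar\rho\bar v)+\partial_x(\bar\rho\bar v^2+\bar p)=0,\qquad\partial_t\bar E+\partial_x((\bar E+\bar p)\bar v)=0,
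\end{equation}
with $\bar E=\bar\rho\bar e+\frac12\bar\rho\bar v^2$ and $\bar p=(\Gamma-1)\bar\rho\bar e$.
The reference state $(\rho_*,v_*,e_*)$ has a positive density and internal energy, and $c_*$ is its sound speed.
We suppose that $v_*>0$, the case $v_*<0$ being symmetric.

The scheme is a one-dimensional version of the segregated staggered schemes of \cite{HLN}.
It solves the internal energy balance, is upwinded with respect to the material velocity only, and contains no Riemann solver and no added viscosity.
The unknowns $\rho_j$, $e_j$ and $p_j=(\Gamma-1)\rho_je_j$ are attached to the cell $j$, and $v_j$ to the face between the cells $j$ and $j+1$.
For positive velocities, the upwind mass flux is $M=\rho v$.
The density and the mass flux on the dual mesh are $\hat\rho=\frac12(\rho+\sT\rho)$ and $\hat M=\frac12(M+\sT M)$.
The scheme reads
\begin{subequations}\label{eq:stag}
\begin{align}
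&\rho^{m+1}-\rho^m+\nu\,DM^m=0,\label{eq:mass}\\
&(\rho e)^{m+1}-(\rho e)^m+\nu\,D(M^me^m)+\nu\,p^mDv^m=S^m,\label{eq:eint}\\
&(\hat\rho v)^{m+1}-(\hat\rho v)^m+\nu\,D(\hat M^mv^m+\sT p^{m+1})=0.\label{eq:mom}
\end{align}
\end{subequations}
The corrective term returns the kinetic energy dissipated in a dual cell to the primal cell with the same index: $S^0=0$ and
\[
S^{m+1}_j=\tfrac12\,\hat\rho^{m+1}_j(v_j^{m+1}-v_j^m)^2+\tfrac\nu2\,\hat M^m_{j-1}\,(v_j^m-v_{j-1}^m)\,(2v_j^{m+1}-v_j^m-v_{j-1}^m).
\]
The initial values are the means of $\bar\rho_0$ and $\bar e_0$ over the primal cells, and of $\bar v_0$ over the dual cells.

\begin{theorem}[Convergence of the staggered scheme]
Suppose that $v_*\ne c_*$, and that $(\bar\rho_0,\bar v_0,\bar e_0)-(\rho_*,v_*,e_*)$ is integrable and has a small enough total variation.
Under the condition \eqref{eq:cfl}, the unknowns $\rho$, $v$ and $e$ of \eqref{eq:stag} remain positive and uniformly bounded in $L^\infty$ and in total variation up to the time $T$.
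As $h\to0$, they converge in $L^1_{\rm loc}$, uniformly in time, to the vanishing viscosity solution of \eqref{eq:euler}.
\end{theorem}

\begin{proof}
By \eqref{eq:mass}, $\hat\rho^{m+1}-\hat\rho^m+\nu D\hat M^m=0$.
Multiplying \eqref{eq:mom} by $v^{m+1}$ and using this relation, we get
\[
\tfrac12(\hat\rho v^2)^{m+1}-\tfrac12(\hat\rho v^2)^m+\tfrac\nu2\,D(\hat Mv^2)^m+\nu\,v^{m+1}D\sT p^{m+1}=-S^{m+1}.
\]
We add \eqref{eq:eint} written at the step $m+1$.
The energy $E^m=(\rho e)^{m+1}+\frac12(\hat\rho v^2)^m$ then satisfies
\[
E^{m+1}-E^m+\nu\,D\bigl((Me)^{m+1}+\tfrac12(\hat Mv^2)^m+v^{m+1}\,\sT p^{m+1}\bigr)=0.
\]
From $u^m=(\rho^m,(\hat\rho v)^m,E^m)$, one computes successively $v^m$, $\rho^{m+1}$, $e^{m+1}$, $p^{m+1}$ and $v^{m+1}$, as rational functions of $\nu$ and of finitely many neighbouring values.
Hence $u^m$ solves a scheme of the form \eqref{eq:fd} which satisfies (H1).
The characteristic speeds are $v_*$ and $v_*\pm c_*$, so (H2) holds.

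The corrective term is quadratic, and the linearised semi-discrete scheme reads, for $h=1$,
\[
(\partial_t+v_*D)\rho+\rho_*Dv=0,\qquad(\partial_t+v_*D)v+\rho_*^{-1}\,\sT Dp=0,\qquad(\partial_t+v_*D)p+\rho_*c_*^2\,Dv=0.
\]
These variables are related to $u$ by an operator with an invertible symbol.
The eigenvalues in (H3) are therefore $-v_*(1-e^{-i\xi})$ and $-v_*(1-e^{-i\xi})\pm2ic_*\sin(\xi/2)$.
Their real part is $-v_*(1-\cos\xi)\le-2v_*\xi^2/\pi^2$, and Theorem \ref{th:main} applies.
Its conclusions carry over to $(\rho,v,e)$, which are Lipschitz functions of finitely many values of $u$.
\end{proof}

\appendix
\section{Estimates with constant coefficients}

We denote by $P_c(\mu)=-(1-e^{-\mu})\,a_c(\mu)$ the symbol of $P_c$.
To give the slow modes the form used in Section \ref{sec:waves}, we normalise the eigenvalues of $a_c(\mu)$ by the factor $(1-e^{-\mu})/\mu$: throughout the paper, $\beta_k(\mu)$ is defined by the property that $-\mu\beta_k(\mu)$ is the $k$-th eigenvalue of $P_c(\mu)$.
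The first lemma is classical; see \cite{Tho} for estimates of this kind.

\begin{lemma}\label{lem:lin}
If $\varepsilon_0$ and $|c|$ are small, the following holds uniformly for $F\in\mathcal V$.
Near $\mu=0$, the functions $\beta_k$ and $r_k$ are holomorphic and real for real $\mu$, and $d_k=-\beta_k'(0)\ge\gamma/2$.
There is $\gamma'>0$ such that $|e^{tP_c(i\xi)}|\le Ce^{-\gamma'\xi^2t}$ for $t\ge0$ and $|\xi|\le\pi$.
For $t\ge1$, the kernel of $De^{tP_c}$ has an $\ell^1$ norm at most $Ct^{-1/2}$.
\end{lemma}

\begin{proof}
The matrix $a_c(0)=f'(c)$ has real simple eigenvalues, which gives the first claim and a uniform diagonalisation near $\mu=0$.
There, $\mathrm{Re}(-i\xi\beta_k(i\xi))=-d_k\xi^2+O(\xi^4)$.
By (H3), $d_k\ge\gamma$ for $F=F_0$ and $c=0$.
This bound, and the negativity of the real parts away from $\xi=0$, persist under perturbation with smaller constants.
The estimate of $e^{tP_c(i\xi)}$ follows.

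For the last claim, we split the symbol with a smooth cut-off.
The part away from $\xi=0$ is exponentially small, and so is its derivative.
The part near $0$ is the sum of $n$ terms $\phi_k$, with $\|\phi_k\|_{L^2}\le Ct^{-3/4}$ and $\|\partial_\xi(e^{i\xi\lfloor\lambda_k(c)t\rfloor}\phi_k)\|_{L^2}\le Ct^{-1/4}$.
We conclude by Carlson's inequality, which bounds the $\ell^1$ norm of the Fourier coefficients of $\phi$ by $C\|\phi\|_{L^2}^{1/2}\|\phi\|_{H^1}^{1/2}$.
\end{proof}

\begin{lemma}\label{lem:div}
Given $\kappa_1\in(0,1)$, there exist $\kappa_2\in(0,\kappa_1]$ and $C$ with the following property.
Let $\mathcal X=\sum_\pi b_\pi\tau_\pi$, with $\sum_\pi|b_\pi|e^{\kappa_1|\pi|}\le1$, annihilate the slow modes at a small state $c$.
Then, for any field $y$ which is Lipschitz in time,
\[
(\mathcal Xy)_j(t)=\int_0^\infty\sum_lY_l(t')\,(\dot y-P_cy)_{j+l}(t-t')\,dt',\qquad\text{with }|Y_l(t')|\le Ce^{-\kappa_2(t'+|l|)}.
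\]
\end{lemma}

\begin{proof}
Let $B_m=\sum_lb_{(m,l)}\sT^l$ and $Y(t)=\sum_{m\le t}B_m\,e^{(t-m)P_c}=\sum_lY_l(t)\,\sT^l$.
Then $Y'=YP_c$ between integers, and $Y$ jumps by $B_m$ at $t=m$.
The identity thus follows from an integration by parts, once the decay of $Y$ is known.

Choose $\xi_0\le\kappa_1/2$ such that, for $|\mu|\le\xi_0$, $P_c(\mu)$ is uniformly diagonalisable with eigenvalues of modulus at most $\kappa_1/2$.
By assumption and analytic continuation, $\sum_mB_m(\mu)\,e^{-mP_c(\mu)}=0$ in this disc.
For $|\xi|\le\xi_0$, the symbol of $Y(t)$ is therefore $-\sum_{m>t}B_m(i\xi)\,e^{(t-m)P_c(i\xi)}=O(e^{-\kappa_1t})$.
For $\xi_0\le|\xi|\le\pi$, it decays exponentially by Lemma \ref{lem:lin}.
Hence $|Y_l(t)|\le Ce^{-\kappa_3t}$ for some $\kappa_3>0$.
The definition of $Y$ also gives $|Y_l(t)|\le e^{Ct-\kappa_1|l|}$.
A weighted geometric mean of these two bounds concludes the proof.
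\end{proof}

\end{document}
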